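\documentclass[12pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The sharp growth exponent for pinned distances\\ of well-distributed sets in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Erd\H{o}s pinned distance problem for well-distributed sets in $\R^3$. For a Delone set $P$, let $t_P(R)$ be the largest number of distinct distances not exceeding $R$ that occur at a single point of $P$. We prove that
\[\limsup_{R\to\infty}\frac{\log t_P(R)}{\log R}\ge 2,\]
which is best possible. In fact $t_P(R)\ge R^{2-\eps}$ at no fewer than half of all dyadic scales. We also show that every homogeneous set of $n$ points has a point with $\gg n^{71/108-\eps}$ distinct distances. This raises the exponent $0.6091$ of Solymosi and T\'oth to $0.6574$; the conjectured value is $2/3$.

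The proof lifts bisectors to differences on a paraboloid. Its new ingredient is a bound on the number of pairs of triangles that have the same three bisectors.
\end{abstract}

\section{Introduction}

The pinned form of the Erd\H{o}s distance conjecture predicts that any $n$ points in $\R^d$ include one from which there are $n^{2/d-o(1)}$ distinct distances to the others. Without the pin, this bound is due to Guth and Katz \cite{GK} for $d=2$ and to Tidor, Yu and Zakharov \cite{TYZ} for $d=3$, and the sharp order for all $d\ge3$ is obtained in \cite{OA2}. With the pin, the planar case was recently proved in \cite{OA1}. In $\R^3$, Aronov, Pach, Sharir and Tardos \cite{APST} reached the exponent $77/141-\eps$, and the recursion of Solymosi and Vu \cite{SV08} turns the planar theorem into the exponent $3/5-\eps$.

The problem has also been studied for sets that are spread out like the lattice. Call $P\subset\R^3$ \emph{separated} if its points are at mutual distance at least $1$. A separated set is a \emph{Delone set} if it meets every ball of some fixed radius. A set of $n$ points is \emph{homogeneous} if it lies in a cube of volume $n$ and has $O(1)$ points in each unit cube. Put
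\[t_P(R)=\sup_{x\in P}\ \#\{|x-y| : y\in P,\ |x-y|\le R\}.\]
For $P=\mathbb{Z}^3$ we have $t_P(R)\le R^2+1$, and the conjecture says that no Delone set does substantially better.

Solymosi and Vu \cite{SV04} proved the exponent $5/9$ for homogeneous sets in $\R^3$. Solymosi and T\'oth \cite{ST06} then showed that such a set has a point with $\gg n^{0.6091}$ distinct distances. For Delone sets this reads
\begin{equation}\label{old} t_P(R)\gg R^{1.827}.\end{equation}

We write $X\ll Y$ for $X=O(Y)$, and $X\sim Y$ if $X\ll Y\ll X$. The notation $X\lesssim Y$ allows in addition a fixed power of the logarithm of the side of the ambient cube. Constants may depend on the fixed parameters $c,\eps,\kappa,\eta$.

Our main result identifies the optimal growth exponent for Delone sets.

\begin{theorem}\label{thm1}
Let $P\subset\R^3$ be a Delone set and let $\eps>0$. The integers $k\ge1$ with $t_P(2^k)\ge 2^{(2-\eps)k}$ have lower density at least $1/2$. In particular,
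\[\limsup_{R\to\infty}\frac{\log t_P(R)}{\log R}\ge2.\]
\end{theorem}

At a prescribed scale the same argument gives the following.

\begin{theorem}\label{thm2}
For every $\eps>0$, each homogeneous set of $n$ points in $\R^3$ contains a point from which there are $\gg n^{\frac{71}{108}-\eps}=n^{\frac23-\frac1{108}-\eps}$ distinct distances.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} is sharp for $\mathbb{Z}^3$, and Theorem \ref{thm2} replaces $1.827$ by $1.972$ in \eqref{old}. We do not prove the full conjecture. We do not reach the sharp exponent at every scale, and our method does not apply to arbitrary finite sets.
\end{remark}

\begin{remark}
Our starting point is an idea of Iosevich, Koh, Pham, Shen and Vinh \cite{IKPSV}. Two pairs have the same bisector exactly when their differences, lifted to a paraboloid, are proportional. For each fixed ratio, the bisector energy of \cite{LSZ} thus becomes an additive energy. The difficulty is that many ratios may occur. We deal with it by passing to triangles, where the three ratios are forced to agree.

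Other ingredients have precedents too. Close pairs in a grid of cubes are used in \cite{SV04,ST06}, and bisectors of triples in \cite{ST01}. Our induction on scales is close in spirit to the proximity method of \cite{SZ}, the energy bound of \cite{JW}, and the broad--narrow argument of \cite{BG}.
\end{remark}

Section 2 derives both theorems from two counting results, which are proved in Section 3.

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We use some elementary facts without comment. In a cube of side $r\ge1$, a separated set has $O(r^3)$ points, of which $O(r^2)$ lie on any plane or sphere and $O(r)$ on any line or circle. If a cube is cut into $D^3$ equal cubes, then a plane or sphere meets $O(D^2)$ of them and a line meets $O(D)$. Dyadic cubes are half-open, and $H(y,y')$ denotes the perpendicular bisector plane of $y\ne y'$.

The first lemma is the Szemer\'edi--Trotter theorem. We apply it in the dual space, where the planes through a given line form a line.

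\begin{lemma}[\cite{SzT}]\label{szt}
Given $B$ points in a real projective space and $k\ge2$, there are $\ll B^2/k^3+B/k$ lines containing at least $k$ of them.
\end{lemma}

The second is a bound on rich planes of the kind used in \cite{ST06}. We include a proof.

\begin{lemma}\label{planes}
Let $P$ be a separated set in a cube of side $s\ge2$, and let $w\ge C_0s$, where $C_0$ is a large absolute constant. There are $\lesssim s^9/w^4$ planes containing at least $w$ points of $P$.
\end{lemma}

\begin{proof}
We may assume that the cube is dyadic. Let $\Pi$ be such a plane; then $P\cap\Pi$ is not collinear. Consider the maximal dyadic cubes $q$ for which $P\cap\Pi\cap q$ is non-empty and collinear. They partition $P\cap\Pi$ and have side at least $1/2$. For some powers of two $r$ and $k$, there are $\gtrsim w/k$ of them that have side $r$ and contain at least $k$ and fewer than $2k$ of these points. As $\Pi$ meets $\ll(s/r)^2$ cubes of side $r$, we get $r^2/k\lesssim s^2/w$. Also $k\ll r$.

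We claim that $P\cap\Pi$ contains $\gtrsim w$ non-collinear triples with $|y-y'|\ll r/k$ and $|y-y''|\ll r$. If $k\ge2$, each chosen cube contains $\gg k$ consecutive pairs at distance $\ll r/k$, and its parent contains a point of $P\cap\Pi$ off their line. If $k=1$, we take one non-collinear triple from each parent.

The whole of $P$ has $\ll s^3(r/k)^3r^3\lesssim s^9/w^3$ such triples, and each determines its plane. Summing over $r$ and $k$ proves the lemma.
\end{proof}

Next comes a bound for the bisector energy of short pairs.

\begin{lemma}\label{energy}
Let $P$ be a separated set in a cube of side $s$, and let $1\le a\ll s$. There are $\ll s^5a^3$ quadruples in $P^4$ with $0<|y-y'|,|z-z'|\le a$ and $H(y,y')=H(z,z')$.
\end{lemma}

A \emph{triangle} is an ordered triple of non-collinear points. Its three bisectors are distinct and share a line, called its \emph{axis}. A triangle has \emph{type} $(a,b,\rho)$ if its shortest side is at most $a$, its longest side is at most $b$, and its circumradius is at most $\rho$. Two distinct triangles $(y_0,y_1,y_2)$ and $(z_0,z_1,z_2)$ are \emph{twins} if $H(y_i,y_k)=H(z_i,z_k)$ for all $i\ne k$. The heart of the paper is the following estimate.

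\begin{theorem}\label{twins}
Let $0<\eps\le1$, let $a,b,\rho,s\ge1$ be powers of two, and let $P$ be a separated set in a cube of side $s$. The number of ordered pairs of twins in $P$, both of type $(a,b,\rho)$, is
\[\ll F(a,b,\rho,s):=s^4ab^2\min\{s,\rho\}\,(abs)^{\eps}.\]
\end{theorem}

Lemma \ref{energy} and Theorem \ref{twins} are proved in Section 3. They imply that if there are few distances at one scale, then there are many throughout a range of smaller scales.

\begin{proposition}\label{key}
Fix $c,\kappa,\eta>0$. Let $N$ be a sufficiently large power of two and put $K=N^\kappa$. Let $P\subset[0,N)^3$ be separated, with $|P|\ge cN^3$ and $t_P(2N)\le N^2/K$. Let $\ell$ be a power of two with $\sqrt N\le\ell\le N$. Then there is a power of two $S$, with $1\le S\le N^\eta\ell^{1/2}/K^2$, such that $t_P(2R)>R^2/K$ for every power of two $R\in[\ell,N]$ satisfying
\begin{equation}\label{window}
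N^{\eta}S/K\le \ell^2/R\le N^{-\eta}K^8S^3.
\end{equation}
\end{proposition}

\begin{proof}
Dyadic cubes of side $\ell$ will be called \emph{cells}.

{\bf Step 1: a graph with few bisectors.} Fix $x\in P$. The cells and the spheres centred at $x$ cut $P$ into $\ll (N^2/K)(N/\ell)^2$ parts. Put $j=\lfloor c_1K\ell^2/N\rfloor\ge2$, where $c_1>0$ is a small constant. After leaving out at most $|P|/2$ points, we can divide the parts into blocks of exactly $j$ points.

For $y\ne y'$, let $w(y,y')$ be the number of $x$ for which $y$ and $y'$ share a block. All these $x$ lie on $H(y,y')$, and
\[\sum_{y,y'}w(y,y')\gg KN^5\ell^2,\qquad \sum_{y'}w(y,y')\ll KN^2\ell^2\quad\text{for each }y.\]
Only $\ll N^3\ell^3$ pairs share a cell. By dyadic pigeonholing there are a power of two $S\ge1$ and a symmetric set $G$ of pairs, each inside a cell, on which $w\sim SKN^2/\ell$ and for which
\[|G|\gtrsim N^3\ell^3/S,\qquad \deg_G(y)\ll\ell^3/S\quad\text{for each }y.\]
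Let $\Theta$ be the set of bisectors of pairs in $G$. Lemma \ref{planes} gives $|\Theta|\lesssim N\ell^4/(KS)^4$. By Cauchy--Schwarz and Lemma \ref{energy}, $|G|^2/|\Theta|\ll N^5\ell^3$. Hence
\begin{equation}\label{Sbound} K^4S^2\lesssim\ell,\end{equation}
which gives the stated bound on $S$.

From now on, suppose that $R\in[\ell,N]$ satisfies \eqref{window} and that $t_P(2R)\le R^2/K$. We shall reach a contradiction.

{\bf Step 2: localization.} For a dyadic cube $Q$ of side $R$, let $G_Q$ be the part of $G$ inside $Q$, and let $\Theta_Q$ be its set of bisectors. We have $|G_Q|\ll|P\cap Q|\ell^3/S\ll R^3\ell^3/S$. So $\gtrsim(N/R)^3$ cubes satisfy $|G_Q|\gtrsim R^3\ell^3/S$. Each plane meets $\ll(N/R)^2$ cubes, and therefore one of these cubes has
\[B:=|\Theta_Q|\lesssim R\ell^4/(KS)^4.\]
Fix this $Q$ and put $X=P\cap Q$. Then $|X|\gtrsim R^3$.

{\bf Step 3: closing paths into triangles.} Put $j'=\lceil K\ell^2/R\rceil$. For $x\in X$, the cells and the spheres centred at $x$ cut $X$ into $\ll R^3/j'$ parts. Divide them into $\ll R^3/j'$ blocks of at most $j'$ points. For $y\ne y'$, let $w'(y,y')$ count the $x\in X$ for which $y$ and $y'$ share a block. Then $\sum w'\ll R^6j'$.

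Fix $x$, and let $n(u)$ be the number of blocks in the cell of $u\in X$, so that $\sum_un(u)\ll\ell^3R^3/j'$. The number of triples $(u,y,y')$ such that $y,y'$ are $G_Q$-neighbours of $u$ in a common block is at least
\[\sum_{u}\frac{\deg_{G_Q}(u)^2}{n(u)}\gg\frac{|G_Q|^2j'}{\ell^3R^3}\gtrsim\frac{j'}{S}|G_Q|.\]
By \eqref{window} we have $j'/S\ge N^\eta$, so the $|G_Q|$ triples with $y=y'$ are negligible. Call $(u,y,y')$ a \emph{path} if $y\neq y'$ are $G_Q$-neighbours of $u$. Summing over $x$ gives
\begin{equation}\label{paths}\sum_{\text{paths}}w'(y,y')\gtrsim R^6\ell^3j'/S^2.\end{equation}

Let $L$ be a sufficiently large power of $\log N$. We remove two kinds of paths.
\begin{itemize}
\item Those with $u$ within $\ell/(SL)$ of the line $yy'$. This distance exceeds $1$ by \eqref{Sbound}, so there are $\ll\ell^3/(SL)^2$ such $u$ for each pair $(y,y')$.
\item Those with $w'(y,y')\le R^3j'/(\ell^3L)$. Note that there are $\ll R^3\ell^6/S^2$ paths in all.
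\end{itemize}
Neither removal affects \eqref{paths}. Each remaining path is a triangle with sides at most $2\ell$ and circumradius $\lesssim\ell S$. Pigeonholing again, we find $S'\gtrsim1$ and a family $\mathcal T$ of these triangles with
\[w'(y,y')\sim S'KR^2/\ell,\qquad|\mathcal T|\gtrsim\frac{R^3\ell^6}{S^2S'}.\]
Since $w'\ll R^2$, we have $S'\ll\ell/K$. Let $\Theta'$ be the set of planes $H(y,y')$ that occur in $\mathcal T$. Lemma \ref{planes}, applied to $X$, gives
\[B':=|\Theta'|\lesssim R\ell^4/(KS')^4.\]

{\bf Step 4: counting twins.} Call a line \emph{rich} if it lies in more than $\sqrt B$ planes of $\Theta_Q$ or in more than $\sqrt{B'}$ planes of $\Theta'$. By Lemma \ref{szt} there are $\ll\sqrt B+\sqrt{B'}$ rich lines. A given line is the axis of $\ll R^3\ell^2$ triangles of $\mathcal T$, because $u$ determines the circumcircle. The proportion of $\mathcal T$ with a rich axis is therefore
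\[\lesssim\frac{\sqrt R}{K^2\ell^2}\Big(S'+\frac{S^2}{S'}\Big)\lesssim K^{-3},\]
where we used \eqref{Sbound}, $S'\ll\ell/K$ and $\sqrt R\le\ell$. We remove these triangles.

Let $\tau$ be the number of distinct triples of bisectors of the remaining triangles. Consider the axes that lie in $\sim p$ planes of $\Theta_Q$ and $\sim p'$ planes of $\Theta'$, where $p\ge2$ and $p'\ge1$ are powers of two. Each carries $\ll p^2p'$ triples, and by Lemma \ref{szt} there are $\ll B^2/p^3$ of them. If $p'\ge2$, there are also $\ll B'^2/p'^3$ of them, so they carry $\ll B^{4/3}B'^{2/3}$ triples. If $p'=1$, there are also $\ll BB'/p$ of them, since two planes determine the axis, so they carry $\ll B^{3/2}B'^{1/2}$ triples. Thus
\[\tau\lesssim B^{4/3}B'^{2/3}+B^{3/2}B'^{1/2}\lesssim\frac{R^2\ell^8}{K^8S^5S'^2}.\]
By \eqref{window}, $|\mathcal T|/\tau\gtrsim (R/\ell^2)K^8S^3S'\gtrsim N^\eta$. By Cauchy--Schwarz, the number of ordered pairs of twins in $\mathcal T$ is then at least
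\[|\mathcal T|^2/\tau-|\mathcal T|\gtrsim K^8SR^4\ell^4.\]
Theorem \ref{twins}, applied to $X$ with $\eps=\min\{\kappa,1\}$, bounds the same number by $\lesssim K^3SR^4\ell^4$. This is impossible for large $N$.
\end{proof}

\paragraph{Proof of Theorem \ref{thm1}:}
Call $k$ \emph{good} if $t_P(2^{k+1})>2^{(2-\eps)k}$. As $\eps$ is arbitrary, it is enough to show that the good integers have lower density at least $1/2$.

Let $m$ be large and not good. Apply Proposition \ref{key} to $P\cap[0,N)^3$ with
\[N=2^m,\qquad \kappa=\eps/2,\qquad \eta=\eps/4,\qquad \ell=2^{\lceil m/2\rceil}.\]
It provides $S=2^\sigma$ with $S^2\le N/\ell$. Every power of two $R\in[N/S^2,N/S]$ lies in $[\ell,N]$ and satisfies $S\le\ell^2/R\le2S^2$, so \eqref{window} holds. Hence $t_P(2R)>R^2/K\ge R^{2-\eps}$. In other words, all integers in $[m-2\sigma,m-\sigma]$ are good. These are more than half of the integers in $[m-2\sigma,m]$, and $m-2\sigma\ge m/2$.

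Now start at any large $k$ and move downwards. At a good integer, remove that integer. At an integer $m$ that is not good, remove the interval $[m-2\sigma,m]$. This partitions all but $O(1)$ of the integers in $[1,k]$ into intervals, each at least half good. $\hfill\square$

\paragraph{Proof of Theorem \ref{thm2}:}
Pass to a separated subset $P\subset[0,N)^3$ with $|P|\gg N^3\sim n$, where $N$ is a power of two. Let $\eps<1/100$, $K=N^{1/36+\eps}$ and $\eta=\eps$, and suppose that $t_P(2N)\le N^2/K$. Let $\ell$ be the largest power of two with $\ell^2\le N^{1-\eta}K^8$.

For large $N$, Proposition \ref{key} gives $S\le N^{1/4+\eta}$. Since $K^9\ge4N^{1/4+3\eta}$, condition \eqref{window} holds for $R=N$. The proposition then yields $t_P(2N)>N^2/K$, a contradiction. Therefore $t_P(2N)>N^{71/36-\eps}\gg n^{71/108-\eps}$. $\hfill\square$

\section{Pairs of triangles with the same bisectors}

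We begin with Lemma \ref{energy}, for which we need Rudnev's point-plane theorem.

\begin{lemma}[\cite{Rud}]\label{rudnev}
Consider $M$ points and $M$ planes in $\mathbb{P}^3(\mathbb{C})$, with at most $k$ of the points on any line. They have $\ll M^{3/2}+kM$ incidences.
\end{lemma}

In the plane, mirror-image segments were reduced to point-plane incidences in \cite{MPPRS}. In space we use Penrose's twistor coordinates \cite{Pen}.

\paragraph{Proof of Lemma \ref{energy}:}
Let $m(H)$ be the number of ordered pairs in $P$ with bisector $H$. We first show that
\begin{equation}\label{s8}\sum_Hm(H)^2\ll s^8.\end{equation}
The planes with $m(H)\le Cs^2$ contribute $\ll s^8$, where $C$ is a large constant. Cut the cube into $O(s^2)$ cubes of side $s^{1/3}$. For any other plane, Cauchy--Schwarz gives $\gg m(H)^2/s^2$ quadruples with $H(y,y')=H(z,z')=H$ and $0<|y-z|\le2s^{1/3}$. In each of them, the reflection in $H(y,y')$ maps the segment $(y,z)$ to the segment $(y',z')$. There are $\ll s^4$ segments of length at most $2s^{1/3}$. So \eqref{s8} follows if we show that the $M\ll s^4$ such segments of any one length form $\ll s^2M$ of these mirror pairs.

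For $v\in\R^3$ put
\[[v]=\begin{pmatrix}v_3&v_1-iv_2\\v_1+iv_2&-v_3\end{pmatrix}.\]
This matrix is Hermitian, $\det[v]=-|v|^2$, and $[u][v]+[v][u]=2(u\cdot v)I$. For a unit vector $u$, choose $\pi_u\in\mathbb C^2\setminus\{0\}$ with $[u]\pi_u=\pi_u$. To the segment that starts at $y$ and has direction $u$, we assign
\[\text{the point }([y]\pi_u:\pi_u)\qquad\text{and the plane }\{(\omega:\pi):\pi_u^*\omega=\pi_u^*[y]\pi\}\]
in $\mathbb P^3(\mathbb C)$. Both assignments are injective, since $\pi_u$ determines $u$ and $[v]$ is invertible for $v\ne0$.

Suppose that $(y',u')$ is the mirror image of $(y,u)$, and put $v=y-y'$. Then $u'=u-2(u\cdot v)v/|v|^2$, so $[u'][v]=-[v][u]$. Thus $[v]\pi_u$ is an eigenvector of $[u']$ with eigenvalue $-1$, and is orthogonal to $\pi_{u'}$. This says that the point of $(y,u)$ lies on the plane of $(y',u')$.

It remains to bound collinear points. Suppose first that a line has the form $\{(Y\pi:\pi)\}$ for a complex matrix $Y$. Its points satisfy $([y]-Y)\pi_u=0$, and the real part of the equation $\det([y]-Y)=0$ confines $y$ to a sphere. Moreover $y$ determines $u$ unless $[y]=Y$. That happens for at most one $y$, which starts $\ll s$ segments. On any other line, all our points have the same $u$, and $[y]\pi_u$ lies on a complex affine line in $\mathbb C^2$. This confines $y$ to a plane. Hence a line contains $\ll s^2$ of our points. Lemma \ref{rudnev} gives $\ll M^{3/2}+s^2M\ll s^2M$ mirror pairs, and \eqref{s8} follows.

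Finally, cut the cube into $\ll(s/a)^3$ cubes of side $a$. The pairs of length at most $a$ with a given bisector start in $\ll(s/a)^2$ of them. By Cauchy--Schwarz, and \eqref{s8} applied in the concentric cubes of side $3a$, the number of quadruples is $\ll(s/a)^2(s/a)^3a^8=s^5a^3$. $\hfill\square$

\bigskip
We turn to Theorem \ref{twins}. Write $\hat y=(y,|y|^2)\in\R^4$. As observed in \cite{IKPSV}, we have $H(y,y')=H(z,z')$ if and only if $\hat z-\hat z'$ is a multiple of $\hat y-\hat y'$. For $\gamma=(\lambda,\xi)\in\R\times\R^4$ with $0<|\lambda|\le1$ and $\gamma\ne(1,0)$, put
\[P_\gamma=\{y\in P:\ \lambda\hat y+\xi=\hat z\text{ for some }z\in P\},\]
and write $z=\gamma y$. We record three facts.
\begin{itemize}
\item[(i)] $P_\gamma$ lies on a sphere or a plane. Indeed, if $\xi=(\xi',\xi_4)$, its points satisfy the non-trivial equation $|\lambda y+\xi'|^2=\lambda|y|^2+\xi_4$.
\item[(ii)] For $y\ne y'$ in $P_\gamma$, the pair $(\gamma y,\gamma y')$ has the same bisector as $(y,y')$ and $|\lambda|$ times its length. The two pairs together determine $\gamma$.
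\item[(iii)] If two triangles are twins, then one is the image of the other under some $\gamma$. Indeed, the three lifted sides of each triangle sum to zero, and any two of them are independent, so the three ratios are equal.
\end{itemize}
Let $W(a,b,\rho)$ count the pairs $(\gamma,T)$ in which $T\subset P_\gamma$ is an unordered triangle of type $(a,b,\rho)$. By (ii) and (iii), the number of pairs of twins in Theorem \ref{twins} lies between $6W$ and $12W$.

Fix $s_0$. Let $\mathcal M$ be the supremum of $W/F$ over all choices of $P,a,b,\rho,s$ with $s\le s_0$. It is finite, and we must bound it independently of $s_0$. Fix a choice with
\begin{equation}\label{extremal}W\ge0.9\,\mathcal MF,\end{equation}
where $W=W(a,b,\rho)$ and $F=F(a,b,\rho,s)$. We may assume that $a\le b\le2\min\{s,\rho\}$, since otherwise we can decrease $a$ or $b$ without changing $W$. Put $U=b/a$.

Call a triangle of type $(a,b,\rho)$ \emph{full} if its shortest side exceeds $a/2$ and its longest side exceeds $b/2$. The other triangles contribute at most $(\frac12+\frac14)\mathcal MF$ to $W$. In a full triangle we fix a shortest side and call it the \emph{base}. The opposite vertex is the \emph{apex}, and the other two sides, which exceed $b/4$, are the \emph{legs}.

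The next lemma disposes of the places where $P_\gamma$ is crowded.

\begin{lemma}\label{prune}
There is a family $\mathcal K$ of pairs $(\gamma,T)$, with $T\subset P_\gamma$ full, such that $W\le0.81\,\mathcal MF+|\mathcal K|$. For fixed $\gamma$, any segment is the base of $\ll U^{2+\eps}$ triangles of $\mathcal K$ and a leg of $\ll1$ of them.
\end{lemma}

\begin{proof}
We use the following observation. If $\{y,p,f\}$ is a triangle of circumradius at most $\rho$ and $y'\ne y$, then one of $\{y,y',p\}$ and $\{y,y',f\}$ is a triangle of circumradius at most
\begin{equation}\label{sine}2\rho\,\max\{|y'-p|,|y'-f|\}/|p-f|.\end{equation}
This follows from the law of sines and the inequality $\sin\angle pyf\le\sin\angle pyy'+\sin\angle y'yf$, where an undefined angle does not arise because $y\notin\{y',p,f\}$.

Choose powers of two $E,L,D_1,D_2,J$, in this order, each large in terms of $\eps$ and the earlier ones. Until the last paragraph of the proof, implied constants do not depend on them. Put $V=EU^{2+\eps}$.

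Fix $\gamma$ and a dyadic cube $q$ of side $a$. Let $A$ be the part of $P_\gamma$ in the concentric cube of side $3a$, and let $Z$ be the part of $P_\gamma$ within $2b$ of the centre of $q$. A full triangle is \emph{active} if its base lies in $A$ and its apex in $Z$. Every full triangle in $P_\gamma$ is active for some $q$, and every point lies in at most $27$ of the sets $A$.

As long as $|A|>\max\{J,|Z|/V\}$, we repeat the following round. Among dyadic cubes $Q$ of side $r\in[a/D_2,a/D_1]$, choose one that maximizes $|A\cap Q|/r^{1+\eps/2}$. Delete $A\cap Q$ from $A$, and discard the triangles that cease to be active.

Consider one round, with $A$ as it stands before the deletion, and put $k=|A\cap Q|$. By (i), $A$ meets $\ll D_1^2$ cubes of side $a/D_1$. So $k\gg|A|D_1^{-2}(D_1r/a)^{1+\eps/2}$, and hence
\begin{equation}\label{klow}|A|/k\ll(a/r)^2\qquad\text{and}\qquad|A|/k\ll D_1(a/r)^{1+\eps/2}.\end{equation}
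As $J$ is large, $k\ge2$, and so $r\ge1$. We shall charge the discarded triangles to triangles of other types in $P_\gamma$ that have a vertex in $A\cap Q$. For fixed $\gamma$, each of the latter is used in $O(1)$ rounds over all $q$, since each point is deleted at most $27$ times.

{\bf Case 1:} $r\ge La/D_2$. By maximality, each dyadic cube of side $r/L$ contains at most $L^{-1-\eps/2}k$ points of $A$. As $L$ is large, the $(r/L)$-neighbourhood of any line contains at most half of $A\cap Q$. Therefore $A\cap Q$ spans $\gg k^3$ triangles of type $(2r,2r,2Lr)$. The number of discarded triangles is at most $k|A||Z|\ll V(a/r)^4k^3$, by \eqref{klow}. Summed over all rounds, all $q$ and all $\gamma$, this case discards
\[\ll\sum_{r\le a/D_1}V(a/r)^4\,W(2r,2r,2Lr)\ll ELD_1^{-2\eps}\mathcal MF\]
pairs. Here we used $F\gg s^{4+\eps}a^{4+2\eps}U^{2+\eps}$.

{\bf Case 2:} $r<La/D_2$. Take a discarded triangle, with base $yp$ and apex $f$, where $y\in A\cap Q$. Let $y'$ be any of the other $k-1$ points of $A\cap Q$. By \eqref{sine}, either $\{y,y',f\}$ is a triangle of type $(2r,2b,16\rho)$, or $\{y,y',p\}$ is a triangle of type $(2r,2a,16\rho)$. A triangle of the first kind arises $\ll|A|$ times, and one of the second kind $\ll|Z|\le V|A|$ times. By \eqref{klow}, this case discards in total
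\[\ll\sum_{r<La/D_2}D_1(a/r)^{1+\eps/2}\big(W(2r,2b,16\rho)+V\,W(2r,2a,16\rho)\big)\ll ED_1(L/D_2)^{\eps/2}\mathcal MF\]
pairs.

When the rounds stop, there are two further possibilities.

{\bf Case 3:} $|Z|\ge V|A|$. We discard all remaining active triangles. Take one, with base $y_0y_1$ and apex $f$, and let $f'\in Z\setminus\{f\}$. By \eqref{sine}, one of the triples $\{f,f',y_i\}$ is a triangle of type $(8b,8b,32U\rho)$. Each such triangle arises $\ll|A|$ times. It has a vertex in $A$, so it is used for $O(1)$ cubes $q$. This case discards in total
\[\ll V^{-1}W(8b,8b,32U\rho)\ll E^{-1}\mathcal MF\]
pairs.

{\bf Case 4:} $|Z|<V|A|$ and $|A|\le J$. For each remaining active triangle $T$, we put $(\gamma,T)$ into $\mathcal K$.

By the choice of the constants, each of Cases 1--3 discards at most $0.02\,\mathcal MF$ pairs. The triangles that are not full account for a further $0.75\,\mathcal MF$. Finally, for fixed $\gamma$, a segment is the base of at most $27VJ$ triangles of $\mathcal K$ and a leg of at most $54J$.
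\end{proof}

\paragraph{Proof of Theorem \ref{twins}:}
By \eqref{extremal} and Lemma \ref{prune}, it suffices to show that
\begin{equation}\label{goal}|\mathcal K|\le0.02\,\mathcal MF+O(F).\end{equation}
Let $D$ be a power of two that is large in terms of $\eps$.

{\bf Case 1:} $s\le D\rho$. By (ii), the base of $T$ and its image determine $\gamma$. Lemmas \ref{energy} and \ref{prune} give
\[|\mathcal K|\ll s^5a^3U^{2+\eps}\le s^5ab^{2+\eps}\le DF.\]

{\bf Case 2:} $s>D\rho$. Now $b\le s$ and $F\gg s^{4+\eps}ab^3$. For an ordered triple of planes, let $\Lambda$ be the number of triangles of type $(a,b,\rho)$ in $P$ that have these bisectors. Their vertices lie within $\rho$ of a common axis. So if we cut the cube into $D^3$ cubes of side $s/D$, their first vertices lie in $O(D)$ of these cubes.

Suppose that $\Lambda\ge CD$, where $C$ is a large absolute constant. Then $\gg\Lambda^2/D$ of these pairs of twins have their first vertices in the same small cube. Such a pair lies in the concentric cube of side $8s/D$. By the definition of $\mathcal M$,
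\[\sum_{\Lambda\ge CD}\Lambda^2\ll D\cdot D^3\mathcal MF(a,b,\rho,8s/D)\ll D^{-\eps}\mathcal MF,\]
with constants independent of $D$. For large $D$, these triples of planes account for at most $0.02\,\mathcal MF$ members of $\mathcal K$.

Let $\mathcal K'$ be the rest of $\mathcal K$, and from now on let constants depend on $D$. Each triple of bisectors, and hence each triangle, occurs $O(1)$ times in $\mathcal K'$. If $a^2\le s$, then $|\mathcal K'|\ll s^3a^3b^3\ll F$ and we are done. So we may assume that $b\le s<a^2$.

Put $g=s^3a^3$ and $m=sa$. The set $P$ has $\ll g$ pairs of length at most $a$, and $\ll gU^3$ pairs of length at most $b$. Call a plane \emph{$a$-popular} if it bisects more than $m$ pairs of length at most $a$, and define \emph{$b$-popular} in the same way. By (ii) and Lemma \ref{prune}, there are $\ll gmU^{2+\eps}$ members of $\mathcal K'$ in which the bisector of the base is not $a$-popular. Likewise there are $\ll gU^3m$ members in which the bisector of some leg is not $b$-popular. Both bounds are $\ll U^3s^4a^4=s^4ab^3\ll F$.

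It remains to count the members of $\mathcal K'$ with three popular bisectors. Put the origin in the cube, and describe an oriented plane $\{x:\nu\cdot x=d\}$ by $(\nu,d)\in S^2\times[-2s,2s]$. Orient the two legs towards the apex. Their bisectors then differ by $O(1/U)$ in $\nu$ and by $O(s/U)$ in $d$. So we can fix $O(U^3)$ boxes of dimensions $O(1/U)\times O(s/U)$ such that, for every full triangle, the two bisectors lie in a common box.

Consider a box containing $(\nu,d)$, and a pair $(y,y')$ of length at most $b$ whose oriented bisector lies in this box. The vector $y'-y$ lies in one of $O(U)$ balls of radius $O(a)$ along the direction $\nu$. Once that ball is chosen, $y$ lies in a slab of thickness $O(s/U)$. Hence there are $\ll U\cdot(s^3/U)\cdot a^3=g$ such pairs. It follows that the $b$-popular planes in the box, together with all the $a$-popular planes, form a set of $\ll g/m=s^2a^2$ planes.

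We apply Lemma \ref{szt} to this set. The lines that lie in at most $sa$ of its planes carry $\ll s^4a^4\log s$ triples of planes. There are $\ll sa$ other lines. Each is the axis of $\ll s^3ab\le s^3a^3$ triangles of type $(a,b,\rho)$, since one endpoint of the base determines the circumcircle. Thus each box accounts for $\ll s^4a^4\log s$ members of $\mathcal K'$. Summing over the boxes gives
\[|\mathcal K'|\ll F+U^3s^4a^4\log s\ll F.\]
This proves \eqref{goal}. Hence $\mathcal M\ll1$, uniformly in $s_0$, and the theorem follows. $\hfill\square$

\end{document}
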